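\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\cc{\curvearrowright}
\def\F{{\mathbb F}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}

\begin{document}
\title{Integrable orbit equivalence does not preserve virtual freeness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that $\Z^2*\Z$ is integrably orbit equivalent to the free group of rank two. This disproves a theorem of Bowen, according to which an accessible group with a strict integrable embedding into a free group must be virtually free. We give a short proof that Bowen's conclusion does hold for groups without one-ended subgroups of subexponential growth, and we determine exactly which one-ended groups admit such an embedding.
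\end{abstract}

\tableofcontents

\section{Introduction}

Orbit equivalence forgets much of the geometry of a group. For instance, a free product of two infinite amenable groups is orbit equivalent to the free group $\F_2$ (see \cite{Ga05}). Some of the geometry is recovered if the orbit cocycles are required to be integrable, as Bader, Furman and Sauer showed for hyperbolic lattices \cite{BFS13} and Austin showed for nilpotent groups \cite{Au16}.

For free groups, Bowen \cite[Theorem 1.1]{Bo17} states that a finitely generated accessible group with a strict integrable embedding into a free group is virtually free. He deduces the same for accessible groups that are integrably orbit equivalent to a free group. {\bf Both statements are false}, so no proof of them at full strength can be given. In this paper we give counterexamples, locate the error, and prove a corrected theorem by a short argument. We are not aware of an earlier correction. Numbered references to \cite{Bo17} are to the arXiv version.

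\subsection{Integrable cocycles}

We use the definitions of \cite{Bo17}. Let $\Gamma$ and $G$ be finitely generated groups, let $|\cdot|$ denote word length, and let $\Gamma\cc(X,\mu)$ be a probability measure-preserving action. A {\bf cocycle} is a measurable map $\alpha:\Gamma\times X\to G$ with $\alpha(gh,x)=\alpha(g,hx)\alpha(h,x)$. For $p\ge1$ we say it is $L^p$ if $|\alpha(g,\cdot)|\in L^p(\mu)$ for all $g$. By the cocycle identity it is enough to check this on generators. An $L^1$ cocycle is a {\bf strict integrable embedding} if, for some constant $C$ and a.e.\ $x$, the map $g\mapsto\alpha(g,x)$ is at most $C$-to-one.

Suppose $\Gamma$ and $G$ have essentially free ergodic measure-preserving actions on $(X,\mu)$ with the same orbits. The equations $\alpha(g,x)x=gx$ and $\beta(h,x)x=hx$, for $g\in\Gamma$ and $h\in G$, define the two orbit cocycles. If the actions can be chosen so that both are $L^1$, the groups are {\bf integrably orbit equivalent} (IOE). In that case $\alpha$ is a strict integrable embedding with $C=1$.

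\begin{thm}\label{thm:counter}
The group $\Z^2$ admits a strict integrable embedding into a free group. Moreover, $\Z^d*\Z$ is IOE to $\F_2$ for every $d\ge2$, with both orbit cocycles $L^p$ for all $1\le p<d$.
\end{thm}

\subsection{Accessible groups and isoperimetry}

A finitely generated group is {\bf accessible} if it is the fundamental group of a finite graph of groups whose edge groups are finite and whose vertex groups are finitely generated with at most one end. The groups in Theorem \ref{thm:counter} are accessible. They contain $\Z^2$, so they are not virtually free. The corrected theorem says that subgroups like $\Z^2$ are the only obstruction.

\begin{thm}\label{thm:main}
Suppose a finitely generated accessible group $\Gamma$ has a strict integrable embedding into a free group. If no finitely generated one-ended subgroup of $\Gamma$ has subexponential growth, then $\Gamma$ is virtually free.
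\end{thm}

In particular Bowen's statement is true for hyperbolic groups: they are accessible by \cite{Du85}, and each of their subgroups is virtually cyclic or contains $\F_2$.

Theorem \ref{thm:main} comes from an exact criterion. For a group $H$ with finite symmetric generating set $S$, and $A\subset H$, put
$$\partial A=\{(g,s)\in A\times S:~gs\notin A\},\qquad I_H(v)=\min_{1\le|A|\le v}\frac{|\partial A|}{|A|}.$$

\begin{thm}\label{thm:criterion}
A finitely generated one-ended group $H$ admits a strict integrable embedding into a free group if and only if
\begin{equation}\label{eq:sum}
\sum_{n\ge0}I_H(2^n)<\infty.
\end{equation}
\end{thm}

So the one-ended counterexamples to Bowen's statement are exactly the one-ended groups satisfying \eqref{eq:sum}. We leave open whether Theorem \ref{thm:main} needs accessibility, and which accessible groups are IOE to a free group.

\medskip
{\bf Sources}. The reduction to vertex groups and Claim 1 of Proposition \ref{prop:amenable} are Bowen's; both are reproved here. Mass transport, and its use in deriving amenability from one-ended invariant trees, come from \cite{BLPS99}. The randomly shifted dyadic grid and the random partitions of Proposition \ref{prop:converse} are standard tools in approximation algorithms \cite{Ar98,Ba96,CKR04}. Related digit constructions of orbit equivalences, and isoperimetric obstructions for amenable targets, appear in \cite{DKLT22}. Sliding the edges of a treeing is a technique from the theory of cost \cite{Ga00}. Theorem \ref{thm:counter} is a discrete analogue of Shalom's theorem \cite{Sh00} that lattices in $SO(n,1)$, uniform or not, are $L^p$ measure equivalent for $p<n-1$. It does not conflict with the stability of hyperbolicity proved in \cite{DKLT24}, which assumes more integrability.

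\section{Preliminaries}

Free groups have finite rank, and are identified with the vertex sets of their Cayley trees with respect to a basis. Invariant null sets are discarded without comment. A finitely generated group $H$ is amenable if and only if $\inf_vI_H(v)=0$. It is one-ended if and only if it is infinite and every $A\subset H$ with $\partial A$ finite is finite or cofinite.

\begin{thm}[\cite{KPS73}]\label{thm:vfree}
The fundamental group of a finite graph of finite groups is virtually free.
\end{thm}

The next lemma is a case of the Coulhon--Saloff-Coste inequality \cite{CS93}.

\begin{lem}\label{lem:growth}
If $H$ satisfies \eqref{eq:sum} then it has subexponential growth.
\end{lem}

\begin{proof}
Suppose $H$ has exponential growth, and let $1\le|A|\le2^n$. Some ball of radius $r=O(n+1)$ about $e$ has at least $2|A|$ elements. As $\sum_{w\in H}|Aw\cap A|=|A|^2$, this ball contains a $w$ with $|Aw\cap A|\le|A|/2$. Then $|A|/2\le|Aw\setminus A|\le r|\partial A|$. So $I_H(2^n)\ge c/(n+1)$ for some $c>0$, and \eqref{eq:sum} fails.
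\end{proof}

\begin{lem}[Mass transport]\label{lem:mtp}
Let $H\cc(X,\mu)$ preserve $\mu$, and let $m_x(g,g')\in[0,\infty]$ be measurable in $x$ and satisfy $m_{hx}(hg,hg')=m_x(g,g')$. Then
$$\int\sum_g m_x(e,g)~d\mu(x)=\int\sum_g m_x(g,e)~d\mu(x).$$
\end{lem}

\begin{proof}
Integrate $m_x(e,g)=m_{g^{-1}x}(g^{-1},e)$ and sum over $g$.
\end{proof}

\section{The Counterexamples}

Let $\Z_2$ denote the $2$-adic integers. Let $Y_d\subset\Z_2^d$ be the set of points with no coordinate in $\Z$, with Haar probability measure. The group $\Z^d$ acts freely and ergodically on $Y_d$ by translation. The binary digits of a point are independent fair bits, and two points of $Y_d$ lie in the same orbit exactly when they differ in finitely many digits.

\begin{prop}\label{prop:Z2}
There is a strict integrable embedding of $\Z^2$ into $\F_4$, with $C=1$.
\end{prop}

\begin{proof}
Write $x\in Y_2$ as $\sum_{n\ge0}2^nx_n$ with $x_n\in\{0,1\}^2$. Let $\F_4$ have basis $\{a_u:~u\in\{0,1\}^2\}$, and put $w_n(x)=a_{x_{n-1}}\cdots a_{x_1}a_{x_0}$. Define
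$$\alpha(g,x)=w_n(g+x)^{-1}w_n(x),$$
where $n$ is any integer such that $(g+x)_j=x_j$ for all $j\ge n$. The value does not depend on $n$, and the cocycle identity follows by telescoping.

If $\alpha(g,x)=\alpha(g',x)$ then $w_n(g+x)=w_n(g'+x)$ for all large $n$. These are positive words, so $g+x$ and $g'+x$ have the same digits, and $g=g'$.

When a standard basis vector $s$ is added to $x$, the carry passes the first $n$ digits with probability $2^{-n}$. So $|\alpha(s,x)|>2n$ with probability at most $2^{-n}$, and $\alpha$ is $L^1$.
\end{proof}

\begin{remark}\label{rem:gap}
The error in \cite{Bo17} is Claim 1 in the proof of Proposition 3.5. It asserts that certain sets $F(n,x)$ have expected boundary size bounded independently of $n$. Its proof takes an estimate valid for a fixed vertex of the tree and applies it to a vertex $r_n(x)$ that depends on $x$. For the cocycle above, $r_n(x)=w_n(x)^{-1}$ and $F(n,x)$ is a square of side $2^n$, so $|\partial F(n,x)|=4\cdot2^n$. The correct replacement is inequality \eqref{eq:key} below. Bowen's theorem on extending cocycles to end compactifications does not rely on this claim.
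\end{remark}

For the orbit equivalence, we span each $\Z^d$-orbit by a binary tree. We then use the free factor $\Z$ to turn the two-to-one parent map into a bijection.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
The first assertion is Proposition \ref{prop:Z2}. For the second, let $s_0,\ldots,s_{d-1}$ be the standard basis of $\Z^d$ and put $v_n=2^{\lfloor n/d\rfloor}s_{n\bmod d}$. Identify $y=\sum_ny_nv_n\in Y_d$ with its string of bits $y_0y_1y_2\cdots$. This string has a unique expression $0^n1\epsilon z$, with $n=n(y)\ge0$, $\epsilon=\epsilon(y)\in\{0,1\}$ and $z$ an infinite string. Define
$$\pi(0^n1\epsilon z)=0^{n+1}1z,\qquad t(y)=\pi(y)-y=-v_n+(1-\epsilon)v_{n+1}\in\Z^d.$$

\noindent{\bf Claim 1}. The edges $\{y,\pi(y)\}$ form a spanning tree of each $\Z^d$-orbit. The distance in this tree from $y$ to $y+s_i$ exceeds $2N$ with probability at most $2^{-N}+2^{-\lfloor N/d\rfloor}$.

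\begin{proof}[Proof of Claim 1]
Since $n(\pi(y))=n(y)+1$, a vertex minimizing $n(\cdot)$ on a cycle would have two distinct images under $\pi$. So there are no cycles. If $n(y),n(y')\le N$ and $y,y'$ agree beyond position $N$, then both reach $0^N1y_{N+1}y_{N+2}\cdots$ in at most $N$ steps. This proves connectedness. For $y'=y+s_i$, each of the events $n(y)>N$ and $n(y')>N$ has probability $2^{-N-1}$, and the carry goes beyond position $N$ with probability at most $2^{-\lfloor N/d\rfloor}$.
\end{proof}

Let $\Gamma=\Z^d*\langle b\rangle$ with $b$ of infinite order. It acts on $Y_d$, with $\Z^d$ acting by translation and $b$ by flipping the bit $y_0$. Let $X=Y_d\times\{0,1\}^\Gamma$ be the product of this action with the Bernoulli shift. The shift is essentially free and mixing, so $\Gamma\cc X$ is essentially free and ergodic. For $x=(y,\omega)\in X$ put
$$P(x)=t(y)\cdot x,\qquad q(x)=b^{\epsilon(y)}\cdot P(x).$$
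On the set where $y$ begins with $0^n1\epsilon$, the map $P$ is a single element of $\Gamma$, and its image is the set where $y$ begins with $0^{n+1}1$. Thus $P$ maps each of the sets $\{\epsilon(y)=0\}$ and $\{\epsilon(y)=1\}$ bijectively onto $\{y_0=0\}$, preserving measure. As $b$ exchanges $\{y_0=0\}$ and $\{y_0=1\}$, the map $q$ is a measure-preserving bijection of $X$. So $q$ and $b$ define an action of $\F_2$.

\medskip
\noindent{\bf Claim 2}. This action is essentially free and has the same orbits as $\Gamma$.

\begin{proof}[Proof of Claim 2]
Fix a free $\Gamma$-orbit $O$. The edges $(x,bx)$ form a line on each $\langle b\rangle$-orbit in $O$. By Claim 1, the edges $(x,P(x))$ form a tree on each $\Z^d$-orbit in $O$. By the normal form for free products, the two families together form a spanning tree of $O$. It remains a tree when each $b$-line is collapsed to a point.

Now consider the Schreier graph on $O$, with edges $(x,bx)$ and $(x,q(x))$. The points $q(x)$ and $P(x)$ lie on the same $b$-line, so collapsing the $b$-lines in this graph gives the same tree as before. A graph that becomes a tree when disjoint subtrees are collapsed is itself a tree. Hence $\F_2$ acts freely and transitively on $O$.
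\end{proof}

In particular the $\F_2$-action is ergodic. It remains to check the orbit cocycles $\alpha:\Gamma\times X\to\F_2$ and $\beta:\F_2\times X\to\Gamma$ on generators. Both send $b$ to $b$. Next, $\beta(q,x)=b^{\epsilon(y)}t(y)$ has length at most $1+4\cdot2^{n(y)/d}$, and $n(y)=n$ with probability $2^{-n-1}$. So $\beta$ is $L^p$ for $p<d$. Finally $P(x)=b^{-\epsilon(y)}q(x)$, so $|\alpha(s_i,x)|$ is at most twice the distance in Claim 1. That distance has an exponential tail, so $\alpha$ is $L^p$ for all finite $p$.
\end{proof}

\section{One-Ended Groups}

In the next two propositions, $H$ has a finite symmetric generating set $S$, and $\alpha:H\times X\to G$ is a strict integrable embedding, with constant $C$, into a free group $G$. Let $T$ be the Cayley tree of $G$. Define $f_x:H\to G$ by $f_x(g)=\alpha(g^{-1},x)^{-1}$. This map is at most $C$-to-one, and the cocycle identity gives
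\begin{equation}\label{eq:equiv}
f_x(e)=e,\qquad f_{hx}(hg)=\alpha(h,x)f_x(g).
\end{equation}
Let $L=\sum_{s\in S}\int|f_x(s)|~d\mu(x)$, which is finite.

\begin{prop}\label{prop:amenable}
If $H$ is one-ended then it is amenable.
\end{prop}

\begin{proof}
\noindent{\bf Claim 1}. For a.e.\ $x$, each $k\in G$ lies on the segment $[f_x(g),f_x(gs)]$ for only finitely many $(g,s)\in H\times S$.

\begin{proof}[Proof of Claim 1]
In each term substitute $x=gy$ and use \eqref{eq:equiv}:
\begin{align*}
\sum_{g,s}\mu\{x:~k\in[f_x(g),f_x(gs)]\}&=\sum_{g,s}\mu\{y:~\alpha(g,y)^{-1}k\in[e,f_y(s)]\}\\
&\le C\sum_s\int\big(|f_y(s)|+1\big)~d\mu(y)<\infty.\qedhere
\end{align*}
\end{proof}

An edge $\tau$ of $T$ divides $T$ into two half-trees. Their preimages under $f_x$ partition $H$, and have finite boundary by Claim 1. Since $H$ is one-ended, exactly one of the preimages is finite. Call it $A_x(\tau)$.

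\medskip
\noindent{\bf Claim 2}. There are infinitely many $\tau$ with $e\in A_x(\tau)$.

\begin{proof}[Proof of Claim 2]
The ball of radius $n$ about $e$ in $T$ has finite preimage. Its complement is a finite union of half-trees, one for each edge leaving the ball. One of these half-trees has infinite preimage, and the corresponding edge $\tau$ satisfies $e\in A_x(\tau)$. Different $n$ give different edges.
\end{proof}

Now let each pair in $\partial A_x(\tau)$ spread a unit of mass evenly over $A_x(\tau)$. That is, put
$$m_x(g,g')=\sum_{\tau:~g,g'\in A_x(\tau)}\frac{\#\{s\in S:~gs\notin A_x(\tau)\}}{|A_x(\tau)|}.$$
By \eqref{eq:equiv} we have $A_{hx}(\alpha(h,x)\tau)=hA_x(\tau)$, so Lemma \ref{lem:mtp} applies. If $e\in A_x(\tau)$ and $s\notin A_x(\tau)$ then $\tau$ lies on $[e,f_x(s)]$. So $e$ sends total mass at most $\sum_s|f_x(s)|$. Comparing this with the mass that $e$ receives gives
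\begin{equation}\label{eq:key}
\int\sum_{\tau:~e\in A_x(\tau)}\frac{|\partial A_x(\tau)|}{|A_x(\tau)|}~d\mu(x)\le L.
\end{equation}
For a.e.\ $x$ the sum is finite and, by Claim 2, has infinitely many terms. So it has arbitrarily small terms, and $H$ is amenable.
\end{proof}

\begin{prop}\label{prop:sum}
If $H$ is amenable then it satisfies \eqref{eq:sum}.
\end{prop}

\begin{proof}
Choose $D\ge2$ so that balls of radius $n$ in $T$ have at most $D^n$ vertices. Fix $n\ge0$, $v=(2D)^n$, a nonempty finite set $A\subset H$, and $x\in X$. Give each vertex $k$ of $T$ the weight $|A\cap f_x^{-1}(k)|$.

There is a set $M$ of at most $|A|/v$ vertices such that every component of $T\setminus M$ has weight at most $v$. To find it, root $T$ at $e$. While the remaining weight exceeds $v$, choose a vertex farthest from the root whose remaining subtree has weight greater than $v$, add it to $M$, and delete that subtree.

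Partition $A$ by grouping the points whose images lie in the same component of $T\setminus M$, and making each point of $A\cap f_x^{-1}(M)$ a singleton. Every part $B$ has at most $v$ elements, so $I_H(v)|A|\le\sum_B|\partial B|$. If $(g,s)\in\partial B$ and $gs\in A$, then $[f_x(g),f_x(gs)]$ meets $M$. In that case either this segment has length greater than $n$, or $f_x(g)$ is within distance $n$ of $M$. The length of the segment is $|f_{g^{-1}x}(s)|$ by \eqref{eq:equiv}. Therefore
$$I_H(v)|A|\le|\partial A|+\#\{(g,s)\in A\times S:~|f_{g^{-1}x}(s)|>n\}+C|S|D^n|A|/v.$$
Integrate over $x$, divide by $|A|$, and use amenability to let $|\partial A|/|A|\to0$:
$$I_H\big((2D)^n\big)\le\sum_{s\in S}\mu\{x:~|f_x(s)|>n\}+C|S|2^{-n}.$$
The right side sums over $n$ to $L+2C|S|$. Since $I_H$ is nonincreasing, \eqref{eq:sum} follows.
\end{proof}

The converse, which is not needed for Theorem \ref{thm:main}, imitates Proposition \ref{prop:Z2} with random partitions in place of dyadic squares.

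\begin{prop}\label{prop:converse}
A finitely generated group $H$ satisfying \eqref{eq:sum} admits a strict integrable embedding into $\F_2$.
\end{prop}

\begin{proof}
For $k\ge0$ let $\delta_k=I_H(2^{2^k})$. By Cauchy condensation, $\sum_k2^k\delta_k<\infty$. Choose $A_k\subset H$ with $1\le|A_k|\le2^{2^k}$ and $|\partial A_k|=\delta_k|A_k|$. Label the elements of $A_k$ by distinct positive words of length $2^k$ in a basis of $\F_2$.

Let $X=[0,1]^{\N\times H}$, with product Lebesgue measure $\mu$ and the action $(hx)(k,g)=x(k,h^{-1}g)$. Given $x$, let $h_k(g)$ be the element of $gA_k^{-1}$ at which $x(k,\cdot)$ is least. Then $g\in h_k(g)A_k$. For $s\in S$, we have $h_k(g)\ne h_k(gs)$ only if the minimum over $gA_k^{-1}\cup gsA_k^{-1}$ is attained in the symmetric difference of these two sets. So
\begin{equation}\label{eq:cut}
\mu\{h_k(g)\ne h_k(gs)\}\le|A_k\triangle A_ks^{-1}|/|A_k|\le2\delta_k.
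\end{equation}

Put $Q_{-1}(g)=\{g\}$ and, for $k\ge0$,
$$Q_k(g)=\{g'\in H:~h_j(g')=h_j(g)\textrm{ for all }j\ge k\}.$$
For each $k$ these sets partition $H$, and $Q_{k-1}(g)\subset Q_k(g)\subset h_k(g)A_k$. By \eqref{eq:cut} and Borel--Cantelli, almost surely any two elements of $H$ lie in a common $Q_k$. Let $u_k(g)$ be the lexicographically least label of an element of $h_k(g)^{-1}Q_{k-1}(g)\subset A_k$. Whenever $Q_k(g)=Q_k(g')$,
\begin{equation}\label{eq:digit}
u_k(g)=u_k(g')\iff Q_{k-1}(g)=Q_{k-1}(g').
\end{equation}

Let $W_k(g)=u_k(g)\cdots u_0(g)$, and define $c_x(g,g')=W_k(g)^{-1}W_k(g')$ for any $k\ge0$ with $Q_k(g)=Q_k(g')$. By \eqref{eq:digit} this does not depend on $k$. We have
$$c_x(g,g')c_x(g',g'')=c_x(g,g''),\qquad c_{hx}(hg,hg')=c_x(g,g'),$$
so $\alpha(g,x)=c_x(g^{-1},e)$ is a cocycle. If $c_x(g,g')=e$ then, comparing positive words, $u_j(g)=u_j(g')$ for all $j\le k$. Downward induction with \eqref{eq:digit} then gives $g=g'$. Hence $\alpha(\cdot,x)$ is injective.

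Finally, for $s\in S$ let $K\ge0$ be least with $Q_K(s^{-1})=Q_K(e)$. Then $|\alpha(s,x)|\le2^{K+2}$, and $K=k+1$ forces $h_k(s^{-1})\ne h_k(e)$. By \eqref{eq:cut},
$$\int|\alpha(s,x)|~d\mu(x)\le4+\sum_{k\ge0}2^{k+4}\delta_k<\infty.$$
So $\alpha$ is $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Necessity of \eqref{eq:sum} follows from Propositions \ref{prop:amenable} and \ref{prop:sum}. Sufficiency is Proposition \ref{prop:converse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a decomposition of $\Gamma$ as in the definition of accessibility, and let $H$ be a vertex group. The restriction of the cocycle to $H\times X$ is again a strict integrable embedding. If $H$ were one-ended, it would satisfy \eqref{eq:sum} by Propositions \ref{prop:amenable} and \ref{prop:sum}. It would then have subexponential growth by Lemma \ref{lem:growth}, contrary to hypothesis. So all vertex groups are finite, and Theorem \ref{thm:vfree} applies.
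\end{proof}

\begin{thebibliography}{DKLT24}

\bibitem[Ar98]{Ar98} S. Arora, Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems, {\em J. ACM} 45 (1998), 753--782.

\bibitem[Au16]{Au16} T. Austin, Integrable measure equivalence for groups of polynomial growth, with an appendix by L. Bowen, {\em Groups Geom. Dyn.} 10 (2016), 117--154.

\bibitem[Ba96]{Ba96} Y. Bartal, Probabilistic approximation of metric spaces and its algorithmic applications, {\em Proc. 37th FOCS} (1996), 184--193.

\bibitem[BFS13]{BFS13} U. Bader, A. Furman and R. Sauer, Integrable measure equivalence and rigidity of hyperbolic lattices, {\em Invent. Math.} 194 (2013), 313--379.

\bibitem[BLPS99]{BLPS99} I. Benjamini, R. Lyons, Y. Peres and O. Schramm, Group-invariant percolation on graphs, {\em Geom. Funct. Anal.} 9 (1999), 29--66.

\bibitem[Bo17]{Bo17} L. Bowen, Integrable orbit equivalence rigidity for free groups, {\em Israel J. Math.} 221 (2017), 471--480; arXiv:1601.00023.

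\bibitem[CKR04]{CKR04} G. Calinescu, H. Karloff and Y. Rabani, Approximation algorithms for the 0-extension problem, {\em SIAM J. Comput.} 34 (2004/05), 358--372.

\bibitem[CS93]{CS93} T. Coulhon and L. Saloff-Coste, Isop\'erim\'etrie pour les groupes et les vari\'et\'es, {\em Rev. Mat. Iberoamericana} 9 (1993), 293--314.

\bibitem[DKLT22]{DKLT22} T. Delabie, J. Koivisto, F. Le Ma\^itre and R. Tessera, Quantitative measure equivalence between amenable groups, {\em Ann. H. Lebesgue} 5 (2022), 1417--1487.

\bibitem[DKLT24]{DKLT24} T. Delabie, J. Koivisto, F. Le Ma\^itre and R. Tessera, On the stability of hyperbolicity under quantitative measure equivalence, arXiv:2411.10250.

\bibitem[Du85]{Du85} M. J. Dunwoody, The accessibility of finitely presented groups, {\em Invent. Math.} 81 (1985), 449--457.

\bibitem[Ga00]{Ga00} D. Gaboriau, Co\^ut des relations d'\'equivalence et des groupes, {\em Invent. Math.} 139 (2000), 41--98.

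\bibitem[Ga05]{Ga05} D. Gaboriau, Examples of groups that are measure equivalent to the free group, {\em Ergodic Theory Dynam. Systems} 25 (2005), 1809--1827.

\bibitem[KPS73]{KPS73} A. Karrass, A. Pietrowski and D. Solitar, Finite and infinite cyclic extensions of free groups, {\em J. Austral. Math. Soc.} 16 (1973), 458--466.

\bibitem[Sh00]{Sh00} Y. Shalom, Rigidity, unitary representations of semisimple groups, and fundamental groups of manifolds with rank one transformation group, {\em Ann. of Math.} 152 (2000), 113--182.

\end{thebibliography}

\end{document}
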